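\documentclass{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\TD}{TD}
\DeclareMathOperator{\re}{Re}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{Quantum commitments are necessary for quantum coin flipping\\ with small bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coin flipping lets two mistrustful parties agree on a random bit. Classical protocols for this task require one-way functions. For quantum protocols, commitments are known to be sufficient, and we ask whether they are necessary. We show that every $r$-message quantum weak coin flipping protocol whose bias against efficient cheaters is at most $c/((r+1)\log(r+1))$ yields an EFI pair, and hence a commitment scheme. In particular, weak or strong coin flipping with negligible bias exists if and only if quantum commitments exist. For strong coin flipping with a constant number of messages we find the exact threshold: improving on Kitaev's bound of $1/\sqrt2$ by any constant yields infinitely-often EFI pairs.
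\end{abstract}

\section{Introduction}

This paper is about the computational hardness needed to flip a coin over a quantum channel. In classical cryptography the answer is one-way functions. In quantum cryptography the corresponding basic assumption is the existence of \emph{EFI pairs}: two efficiently generated quantum states which are statistically far apart, but which no efficient test can distinguish \citep{BCQ}. EFI pairs are equivalent to quantum commitments, oblivious transfer and secure computation. Coin flipping follows from them, but to our knowledge the converse has been open; see Section \ref{sec:background}. The following example explains why the known arguments miss it.

\subsection{Motivation: coin flipping by telephone}

In the protocol of \citet{Blum}, Alice commits to a random bit, Bob announces a random bit, and Alice opens her commitment. The outcome is the parity of the two bits. Here the source of hardness is visible, because the protocol contains a commitment. A general protocol need not have any message that plays this role.

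The known derivations of EFI pairs from two-party computation use a secret input, which an honest-but-curious party must fail to learn. Coin flipping has no inputs, and it is trivial for honest-but-curious parties. The classical derivations of one-way functions use a cheater who samples continuations of the transcript, and a quantum protocol has no transcript. Moreover, quantum communication helps even without hardness: weak coin flipping is then possible with any constant bias \citep{Mochon}. A reduction must therefore be quantitative, and must fail for these protocols.

\subsection{Contributions}

We show that coin flipping belongs among the tasks equivalent to quantum commitments. Our results are the following.
\begin{enumerate}
\item We construct an EFI pair from any $r$-message weak coin flipping protocol with bias at most $c/((r+1)\log(r+1))$, where $c$ is an absolute constant and $r$ may be any polynomial (Theorem \ref{thm:weak}). This is a quantum counterpart of the theorem of \citet{IL}.
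\item We deduce that any such protocol can be converted into a three-message strong coin flipping protocol with negligible bias, and that both primitives are equivalent to commitments (Corollary \ref{cor:equiv}).
\item For a constant number of messages, we show that any constant improvement on Kitaev's bound yields infinitely-often EFI pairs (Theorem \ref{thm:strong}). This threshold is sharp, since Kitaev's bound can be approached with no assumption.
\end{enumerate}
We do not settle the case of constant bias with a growing number of messages.

\medskip\noindent
Section \ref{sec:problem} sets up the problem, describes our construction and reviews earlier work. Section \ref{sec:theory} states the results and works through two examples. Complete proofs are in the Supplementary Materials.

\section{Problem and method}\label{sec:problem}

\subsection{Problem statement and notation}

All objects depend on a security parameter $n$, which we usually suppress. Honest parties and state generators are uniform polynomial-time quantum algorithms. An \emph{efficient} cheater or distinguisher is a polynomial-time quantum algorithm. In Theorem \ref{thm:weak} it may be uniform, have classical advice, or have quantum advice, as long as hypothesis and conclusion use the same convention. In Theorem \ref{thm:strong} it is uniform. Gates have efficiently computable entries, and we ignore the exponentially small errors of compiling them.

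We write $\TD(\rho,\rho')=\frac12\|\rho-\rho'\|_1$ and $F(\rho,\rho')=\|\sqrt\rho\sqrt{\rho'}\|_1$. Logarithms are to base 2, and inner products are linear in the second argument.

In a protocol, Alice and Bob share no initial state and exchange $r=r(n)\ge1$ alternating quantum messages of prescribed lengths. Each then outputs $0$, $1$ or $\bot$ (abort). We put $m=r+1$.

\begin{definition}[Coin flipping]
A protocol is a weak coin flip with bias $\eps=\eps(n)$ if the following hold for all large $n$, where ``large'' may depend on the cheater.
\begin{enumerate}
\item[(A1)] For each $z\in\{0,1\}$, the honest parties both output $z$ with probability at least $\frac12-\eps$.
\item[(A2)] Every efficient Alice makes honest Bob output $0$ with probability at most $\frac12+\eps$.
\item[(A3)] Every efficient Bob makes honest Alice output $1$ with probability at most $\frac12+\eps$.
\end{enumerate}
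It is a strong coin flip with bias $\eps$ if, in addition, the error in (A1) is negligible and (A2), (A3) hold for both output bits. Negligible bias means bias $n^{-a}$ for every $a$.
\end{definition}

\begin{definition}[EFI pair]
Let $\mathcal N$ be an infinite set of integers. Two efficiently generated states $\rho_0,\rho_1$ form an EFI pair on $\mathcal N$ if, as $n\to\infty$ in $\mathcal N$, the quantity $1-\TD(\rho_0,\rho_1)$ is negligible and every efficient test $D$ has negligible advantage $|\Pr[D(\rho_0)=1]-\Pr[D(\rho_1)=1]|$. We speak of an EFI pair when $\mathcal N=\mathbb N$, and of an infinitely-often EFI pair when $\mathcal N$ is some infinite set.
\end{definition}

Purifying an honest party does not affect the other party's view, so we may describe the protocol as follows. All qubits start in $|0\rangle$. At step $j$ the sender applies a unitary $U_j$ to its qubits and hands some of them over. Let $A_j$ and $B_j$ be the qubits held by Alice and Bob after step $j$, for $0\le j\le r$. The final state is $\psi$. The outputs are given by efficiently measurable projections $\Pi^A_z$ on $A_r$ and $\Pi^B_z$ on $B_r$.

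We refer everything to the final time. With $W_j=U_r\cdots U_{j+1}$, an operator $X$ on $A_j$ or $B_j$ is identified with $W_jXW_j^*$. For a vector $v$ and $P\in\{A,B\}$, we write $v|_{P_j}$ for the reduced state of $W_j^*v$ on $P_j$. With this convention, each message shrinks the sender's algebra of operators and enlarges the receiver's. If a cheater follows the purified protocol but inserts a unitary $u_j$ after each step $j$, the final state is $u_r\cdots u_0\psi$.

\subsection{Proposed construction}\label{sec:construction}

The vector $\psi$ has two components, according to whether Bob outputs $0$. We keep these components fixed and change only their coefficients. Put
\begin{equation}
O=2\Pi^B_0-1,\qquad \xi=O\psi,\qquad y_0=\frac{\psi-i\xi}{\sqrt2},\qquad y_1=\frac{\psi+i\xi}{\sqrt2}.
\end{equation}
Since $y_0=e^{-i\pi O/4}\psi$ and $y_1=e^{i\pi O/4}\psi$, both are efficiently generated unit vectors. To encode a bit $z$, we prepare $y_z$, run the protocol backwards to a random step, and reveal the qubits of a random party:
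\begin{equation}
\sigma_z=\frac1{2m}\sum_{j=0}^r\ \sum_{P\in\{A,B\}}|j,P\rangle\langle j,P|\otimes y_z|_{P_j}.
\end{equation}
Registers are padded with zeros to a common size. For $0\le\lambda\le1$ let $\sigma_\lambda=(1-\lambda)\sigma_0+\lambda\sigma_1$. Our candidate pair is
\begin{equation}\label{eq:pair}
\rho_0=\sigma_{1/4}^{\otimes k},\qquad \rho_1=\sigma_{3/4}^{\otimes k},
\end{equation}
with $k$ chosen below. We will show that in any correct protocol the parties must hold some information about $z$ along the way. We will also show that a party who can extract this information efficiently can bias the coin.

\begin{remark}
The construction runs the circuits of the protocol and their inverses. It therefore does not conflict with the result of \citet{Kent} that an ideal coin, used as a trusted box, does not give unconditionally secure commitments.
\end{remark}

\subsection{Background and related literature}\label{sec:background}

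\subsubsection{Classical coin flipping}

\citet{IL} showed that coin flipping with negligible bias implies one-way functions. \citet{MPS} treated constant-round protocols with any nontrivial bias. \citet{HO} treated strong protocols of any length with bias below $1/\sqrt2-1/2$, and \citet{BHT} treated weak protocols with any constant bias. These works concern classical protocols, and their attacks condition on the transcript.

\subsubsection{Unconditionally secure quantum coin flipping}

Kitaev proved that in every quantum protocol, the two parties' probabilities of forcing an outcome have product at least the honest probability of that outcome; see \citet{ABDR}. Thus a strong coin flip has bias at least $1/\sqrt2-1/2$ against unbounded cheaters. \citet{CK} approach this value arbitrarily closely, using the weak protocols of \citet{Mochon}. \citet{Miller} showed that weak coin flipping with bias $\eps$ needs $\exp(\Omega(1/\sqrt\eps))$ messages. These lower bounds come from semidefinite programs of exponential size. They do not supply efficient attacks, or say what hardness is needed to evade them.

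\subsubsection{EFI pairs}

Building on \citet{Yan}, \citet{BCQ} showed that EFI pairs are equivalent to commitments, to oblivious transfer, and to secure computation of functions with an insecure minor. That condition involves the parties' inputs and excludes coin flipping. We use one result from this literature.

\begin{fact}[Polarization; \citealp{BQSY}]\label{fact:polar}
Let $\alpha,\beta\in(0,1)$ be constants with $\beta<\alpha^4$, and let $\mathcal N$ be infinite. Suppose that an efficiently generated pair has trace distance at least $\alpha$ for all large $n\in\mathcal N$, and that every efficient test has advantage at most $\beta$ for all large $n\in\mathcal N$. Then there is an EFI pair on $\mathcal N$.
\end{fact}

This is the usual consequence of their XOR lemma, which bounds the advantage against an $l$-fold XOR by $\beta^{l/2}$ plus a negligible term. One takes an XOR with $l=O(\log n)$, then $\lceil n\alpha^{-2l}\rceil$ copies, then an $n$-fold XOR. Their reduction is uniform, keeps the security parameter fixed, and uses polynomially many copies of any advice. It therefore applies on any set $\mathcal N$ and in each of our conventions.

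\subsubsection{Techniques}

Lemma \ref{lem:far} uses the identity between coherent information and a difference of Holevo quantities \citep{SW}. It is in the spirit of the round-dependent information bounds of \citet{JRS}. The link between detecting a relative phase and performing a transformation appears in \citet{AAS}.

Lemma \ref{lem:close} uses the first-order Hoeffding projection of a test (see \citealp{GB} for the quantum version), and simulates a Hamiltonian from samples as in \citet{LMR}. For classical distributions, a related reduction of many-sample tests to single-sample scores is due to \citet{MPV}.

Proposition \ref{prop:haag} is a computational form of the equivalence between Uhlmann's theorem and Haag duality \citep{LSW}. Proposition \ref{prop:kitaev} adapts Kitaev's argument to von Neumann algebras.

\section{From coin flipping to EFI pairs}\label{sec:theory}

Section \ref{sec:weak} analyzes the pair \eqref{eq:pair} and derives the equivalence with commitments. Section \ref{sec:strong} uses a different argument to reach Kitaev's bound when $r$ is constant. Section \ref{sec:examples} gives examples.

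\subsection{Weak coin flipping with any number of messages}\label{sec:weak}

The statistical distance of our pair depends only on the correctness of the protocol.

\begin{lemma}\label{lem:far}
There is an absolute constant $c_1>0$ such that, if (A1) holds with $\eps\le1/5$, then
\[
\TD(\rho_0,\rho_1)\ge1-\exp\left(-\frac{c_1k}{m\log m}\right).
\]
\end{lemma}
\begin{proof} See the Supplementary Materials, Section \ref{app:far}. \end{proof}

Security of the protocol limits the advantage of efficient tests.

\begin{lemma}\label{lem:close}
Let $k$ and $1/\beta\ge1$ be polynomially bounded and efficiently computable. If (A1)--(A3) hold with $\eps<\beta^2/(64k)$, then every efficient test distinguishes $\rho_0$ from $\rho_1$ with advantage less than $\beta$ for all large $n$.
\end{lemma}
\begin{proof} See the Supplementary Materials, Section \ref{app:close}. \end{proof}

A hybrid argument would give a single-copy test with advantage $\beta/k$, and a cheating gain of order $\beta^2/k^2$. We instead extract a single-copy score whose variance is also $O(1/k)$, and this saves a factor $k$.

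\begin{theorem}\label{thm:weak}
There is an absolute constant $c>0$ with the following property. If there is an $r$-message quantum weak coin flip with bias
\[
\eps\le\frac{c}{(r+1)\log(r+1)},
\]
then EFI pairs exist. If the bias is negligible, then \eqref{eq:pair} is itself an EFI pair for $k=\lceil nm\log m\rceil$.
\end{theorem}

\begin{corollary}\label{cor:equiv}
The following are equivalent:
\begin{enumerate}
\item[(i)] EFI pairs exist;
\item[(ii)] there is a three-message strong coin flip with negligible bias;
\item[(iii)] there is a weak coin flip with negligible bias;
\item[(iv)] there is a weak coin flip satisfying the bound of Theorem \ref{thm:weak}.
\end{enumerate}
\end{corollary}
\begin{proof} See the Supplementary Materials, Section \ref{app:weak}, for both results. \end{proof}

The bias in Theorem \ref{thm:weak} has to decrease with $r$. Mochon's protocols achieve any constant bias with constant size, so a theorem allowing a fixed constant would prove unconditionally that EFI pairs exist.

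\subsection{Strong coin flipping with a constant number of messages}\label{sec:strong}

Strong coin flipping has a constant information-theoretic threshold. For constant $r$, we show that hardness becomes necessary exactly at that threshold.

\begin{theorem}\label{thm:strong}
Consider a protocol with a constant number of messages, and constants $p,p_A,p_B$. Suppose that for all large $n$:
\begin{enumerate}
\item[(B1)] the honest parties both output $0$ with probability at least $p$;
\item[(B2)] every efficient Alice makes honest Bob output $0$ with probability at most $p_A$;
\item[(B3)] every efficient Bob makes honest Alice output $0$ with probability at most $p_B$.
\end{enumerate}
If $p_Ap_B<p$, then infinitely-often EFI pairs exist. In particular, this conclusion holds for a strong coin flip with a constant number of messages and any constant bias $\eps<1/\sqrt2-1/2$.
\end{theorem}
\begin{proof} See the Supplementary Materials, Section \ref{app:strong}. \end{proof}

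The proof passes to a limit in which only efficient operations remain. Call a sequence of operators $X=(X_n)$ \emph{block-encoded} if $X_n=(1\otimes\langle0|)C_n(1\otimes|0\rangle)$ for a uniform family of polynomial-size unitary circuits $C_n$. Call it \emph{efficient} if it is a finite linear combination of block-encoded sequences, with coefficients independent of $n$. The efficient sequences on the qubits of the protocol form a unital $*$-algebra $\mathcal E$.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. Give $\mathcal E$ the semi-inner product $\lim_{\mathcal U}\ip{X_n\psi_n}{Y_n\psi_n}$, and let $\mathcal H$ be the resulting Hilbert space. The algebra $\mathcal E$ acts on $\mathcal H$ by bounded operators, through left multiplication. We write $\psi$ also for the class of the identity.

Let $\mathcal A_j,\mathcal B_j\subset\mathcal E$ consist of the efficient sequences on $A_j$ and on $B_j$. Let $M_j=\mathcal A_j''$ and $N_j=\mathcal B_j''$ be the von Neumann algebras they generate, where a prime denotes the commutant. Clearly $M_j\subset N_j'$. The absence of EFI pairs forces equality, a property known as Haag duality.

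\begin{proposition}\label{prop:haag}
If infinitely-often EFI pairs do not exist, then $M_j=N_j'$ for every $j$.
\end{proposition}
\begin{proof} See the Supplementary Materials, Section \ref{app:haag}. \end{proof}

Haag duality is enough for Kitaev's bound. Give the cheater a private register $\ell^2$, with basis $e_1,e_2,\dots$. For $v\in\mathcal H\otimes\ell^2$ define
\begin{align}
f^A_j(v)&=\sup\big\{\|\Pi^B_0T_r\cdots T_jv\|^2:\ T_l\in M_l\,\bar\otimes\,B(\ell^2),\ \|T_l\|\le1\big\},\\
f^B_j(v)&=\sup\big\{\|\Pi^A_0T_r\cdots T_jv\|^2:\ T_l\in N_l\,\bar\otimes\,B(\ell^2),\ \|T_l\|\le1\big\}.
\end{align}
Put $p_A^*=f^A_0(\psi\otimes e_1)$ and $p_B^*=f^B_0(\psi\otimes e_1)$.

\begin{proposition}\label{prop:kitaev}
If $M_j=N_j'$ for every $j$, then $p_A^*p_B^*\ge\ip{\psi}{\Pi^A_0\Pi^B_0\psi}$.
\end{proposition}
\begin{proof} See the Supplementary Materials, Section \ref{app:kitaev}. \end{proof}

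To finish the proof of Theorem \ref{thm:strong}, we approximate the operators $T_l$ by efficient ones. Each approximation has its own polynomial running time, and this is why $r$ must be constant.

\subsection{Examples}\label{sec:examples}

The first example shows what our construction does when the protocol contains a commitment.

\begin{example}[Blum's protocol]
Suppose that Alice commits to $a$ by sending one half of a state $\varphi_a$, and that Bob generates his bit by applying a Hadamard gate to a fresh qubit. After the first message, $y_z$ corresponds to
\[
\frac12\sum_{a\in\{0,1\}}|a\rangle\,\varphi_a\,\big(|0\rangle-i(-1)^{a\oplus z}|1\rangle\big),
\]
where the last qubit is Bob's. Thus Bob holds a commitment to a random bit $a$, together with $a\oplus z$ written in the eigenbasis of the Pauli matrix $Y$. This state determines $z$ if the commitment is statistically binding. It hides $z$ if the commitment is computationally hiding.
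\end{example}

The second example shows that Theorem \ref{thm:strong} is sharp.

\begin{example}[Cheating probabilities near $1/\sqrt2$]
A constant-round strong coin flip in which no efficient party can force an outcome with probability above $0.707$ yields infinitely-often EFI pairs, because $0.707^2<1/2$. With $0.708$ in place of $0.707$, a protocol of constant size exists unconditionally \citep{CK}.
\end{example}

\section{Discussion}

Coin flipping has no secret inputs, and a quantum protocol for it need not contain a commitment. We have shown that every protocol with sufficiently small bias nevertheless hides a bit, namely a phase attached to its outcome. Consequently negligible-bias coin flipping is equivalent to quantum commitments. For strong protocols with a constant number of messages, hardness is needed as soon as Kitaev's bound is beaten.

Three questions remain. First, Theorem \ref{thm:strong} gives security only on an infinite set of parameters and against uniform tests. Second, we do not know whether it holds for polynomially many messages, as the classical theorem of \citet{HO} does. Third, for weak coin flipping there is a gap between our threshold, of order $1/(r\log r)$, and Miller's information-theoretic bound, of order $1/\log^2r$. The cheater in Lemma \ref{lem:close} deviates at a single step, so closing this gap is likely to require attacks that are coordinated over many steps.

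\appendix
\section{Supplementary Materials}

\subsection{Proof of Lemma \ref{lem:far}}\label{app:far}

\begin{proof}
Let $S$ be the von Neumann entropy, and let $\chi(\rho,\rho')=S(\frac{\rho+\rho'}2)-\frac12S(\rho)-\frac12S(\rho')$ be the Holevo quantity. It cannot increase under a channel.

\emph{Two ensembles with the same average.} We have
\[
\tau:=\tfrac12(\psi\psi^*+\xi\xi^*)=\tfrac12(y_0y_0^*+y_1y_1^*).
\]
Define
\[
a_j=\chi(\psi|_{A_j},\xi|_{A_j}),\qquad a_j'=\chi(y_0|_{A_j},y_1|_{A_j}),
\]
and define $b_j,b_j'$ in the same way on $B_j$. The two reduced states of a pure state have equal entropy. Hence
\begin{equation}\label{eq:coherent}
a_j-b_j=S(\tau|_{A_j})-S(\tau|_{B_j})=a_j'-b_j'.
\end{equation}
Call this common value $d_j$. Since $a_j',b_j'\ge0$, we have $|d_j|\le a_j'+b_j'$.

\emph{The two ends.} The vectors $\psi$ and $\xi$ differ by a unitary on $B_r$. So $a_r=0$, and $a_r+b_r=|d_r|$.

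At step $0$, the vector $\psi$ corresponds to the all-zero state. Let $q_P$ be the probability that measuring $\xi|_{P_0}$ gives a nonzero string. By (A1), $|\ip\psi\xi|\le2\eps\le2/5$, and so
\[
q_A+q_B\ge1-|\ip\psi\xi|^2\ge21/25.
\]
Given a uniform choice between $\psi$ and $\xi$, measuring $P_0$ identifies the choice with probability $q_P/2$. It therefore gives at least $q_P/2$ bits of information. Thus $a_0+b_0\ge21/50$.

\emph{One message.} By monotonicity of $\chi$, one of $a_j-a_{j-1}$ and $b_j-b_{j-1}$ is nonnegative and the other is nonpositive. The absolute value of their sum is then at most that of their difference:
\[
|(a_j+b_j)-(a_{j-1}+b_{j-1})|\le|d_j-d_{j-1}|\le|d_j|+|d_{j-1}|.
\]
Summing over $j$ gives $21/50\le2\sum_{j=0}^r|d_j|$. The label $(j,P)$ in $\sigma_z$ is classical and independent of $z$, so
\begin{equation}\label{eq:holevo}
\chi(\sigma_0,\sigma_1)=\frac1{2m}\sum_{j=0}^r(a_j'+b_j')\ge\frac1{10m}.
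\end{equation}

\emph{From information to distance.} Put $F=F(\sigma_0,\sigma_1)$. By Uhlmann's theorem the two states have purifications with overlap $F$. The Holevo quantity of these purifications is $h((1-F)/2)$, where $h$ is the binary entropy. So $h((1-F)/2)\ge1/(10m)$. Since $h(x)\le x\log(e/x)$ and $m\ge2$, we obtain $1-F\ge8c_1/(m\log m)$ for an absolute constant $c_1>0$.

There is a measurement whose outcome distributions $s,t$ on $\sigma_0,\sigma_1$ satisfy $\sum\sqrt{st}=F$ \citep{FC}. On $\sigma_{1/4}$ and $\sigma_{3/4}$ it gives $s'=(3s+t)/4$ and $t'=(s+3t)/4$. Measurement cannot decrease fidelity, so
\[
1-F(\sigma_{1/4},\sigma_{3/4})\ge\frac12\sum\frac{(s'-t')^2}{(\sqrt{s'}+\sqrt{t'})^2}
\ge\frac1{16}\sum\frac{(s-t)^2}{s+t}
\ge\frac1{16}\sum(\sqrt s-\sqrt t)^2=\frac{1-F}8.
\]
Fidelity is multiplicative and trace distance is at least one minus fidelity. The lemma follows.
\end{proof}

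\subsection{Proof of Lemma \ref{lem:close}}\label{app:close}

\begin{proof}
Suppose that an efficient test has advantage at least $\beta$ for infinitely many $n$. Let $0\le D\le1$ be its acceptance operator. After complementing the output if necessary, $\Tr D(\rho_0-\rho_1)\ge\beta$ for infinitely many $n$. We work with such $n$.

\emph{A single-copy score.} Let $f(\lambda)=\Tr D\sigma_\lambda^{\otimes k}$. For $1\le l\le k$ define $G_{\lambda,l}$ by
\[
\Tr G_{\lambda,l}X=\Tr D\big(\sigma_\lambda^{\otimes(l-1)}\otimes X\otimes\sigma_\lambda^{\otimes(k-l)}\big)\quad\text{for all }X,
\]
and let $G_\lambda=\frac1k\sum_lG_{\lambda,l}$. Then $f'(\lambda)=-k\Tr G_\lambda(\sigma_0-\sigma_1)$. For $\lambda$ uniform on $[1/4,3/4]$, it follows that
\begin{equation}\label{eq:gap}
\mathbb E\,\Tr G_\lambda(\sigma_0-\sigma_1)=\frac2k\big(f(1/4)-f(3/4)\big)\ge\frac{2\beta}k.
\end{equation}

Fix $\lambda$ and put $g_l=G_{\lambda,l}-f(\lambda)$, so that $\Tr\sigma_\lambda g_l=0$. Let $\Omega=\sigma_\lambda^{\otimes k}$, let $R$ be the sum over $l$ of $g_l$ acting on copy $l$, and let $V=\sum_l\Tr\sigma_\lambda g_l^2$. The cross terms in $\Tr\Omega R^2$ vanish, so $\Tr\Omega R^2=V$. The definition of $G_{\lambda,l}$, with $X=g_l\sigma_\lambda$, gives $\Tr\Omega(D-f(\lambda))R=V$. By the Cauchy--Schwarz inequality,
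\[
V\le\Tr\Omega(D-f(\lambda))^2\le1/4.
\]
Convexity of $X\mapsto\Tr\sigma_\lambda X^2$ now gives $\Tr\sigma_\lambda(G_\lambda-f(\lambda))^2\le1/(4k)$. For $\lambda\in[1/4,3/4]$ we have $\sigma_{1/2}\le2\sigma_\lambda$, and hence
\begin{equation}\label{eq:var}
\Tr\sigma_{1/2}(G_\lambda-f(\lambda))^2\le\frac1{2k}.
\end{equation}

Let $J$ be the isometry that attaches the label $(j,P)$ and the padding to the register $P_j$. Put $g=J^*(G_\lambda-f(\lambda))J$. This is a Hermitian operator on $P_j$, and $g^2\le J^*(G_\lambda-f(\lambda))^2J$. Expanding $y_0$ and $y_1$ gives
\[
\ip{y_0}{gy_0}-\ip{y_1}{gy_1}=2\re\ip\xi{ig\psi}.
\]
Recall also that $y_0y_0^*+y_1y_1^*=\psi\psi^*+\xi\xi^*$. Averaging over uniform $\lambda$, $j$ and $P$, the bounds \eqref{eq:gap} and \eqref{eq:var} therefore give
\begin{equation}\label{eq:moments}
\mathbb E\,\re\ip\xi{ig\psi}\ge\frac\beta k,\qquad
\mathbb E\big(\|g\psi\|^2+\|g\xi\|^2\big)\le\frac1k.
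\end{equation}

\emph{The attack.} Party $P$ picks $\lambda$ and $j$ uniformly and follows the purified protocol, except that it applies $e^{is\eta g}$ after step $j$. Here $\eta=\beta/4$, with $s=1$ for Alice and $s=-1$ for Bob. The cheater wins on the projection $\Pi$, which is $\Pi^B_0$ for Alice and $\Pi^A_1$ for Bob.

By (A1), $\|\Pi\psi\|^2\ge\frac12-\eps$, and
\[
\Pi\psi=\tfrac12(\psi+s\xi)+\zeta\quad\text{with}\quad\|\zeta\|^2\le2\eps.
\]
Indeed, $\zeta=0$ for Alice. For Bob, $\zeta=(\Pi^A_1-1+\Pi^B_0)\psi$, and this operator vanishes on the outcomes $(0,0)$ and $(1,1)$.

Write the final state as $\psi+w$, where $w=(e^{is\eta g}-1)\psi$. Then $\|w\|\le\eta\|g\psi\|$ and $2\re\ip\psi w=-\|w\|^2$. Also $e^{is\eta g}-1-is\eta g=g\,\phi(g)\,g$ for a function $\phi$ with $|\phi|\le\eta^2/2$. So
\[
s\re\ip\xi w\ge\eta\re\ip\xi{ig\psi}-\tfrac12\eta^2\|g\xi\|\,\|g\psi\|.
\]
Using $2|\ip\zeta w|\le2\eps+\|w\|^2$, we find
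\begin{align*}
\|\Pi(\psi+w)\|^2&\ge\|\Pi\psi\|^2+\re\ip\psi w+s\re\ip\xi w+2\re\ip\zeta w\\
&\ge\tfrac12-3\eps+\eta\re\ip\xi{ig\psi}-2\eta^2\big(\|g\psi\|^2+\|g\xi\|^2\big).
\end{align*}
By \eqref{eq:moments}, the average of Alice's and Bob's winning probabilities is at least
\begin{equation}\label{eq:win}
\frac12-3\eps+\frac{\eta\beta-2\eta^2}k=\frac12-3\eps+\frac{\beta^2}{8k}.
\end{equation}

\emph{Efficiency.} The scalar $f(\lambda)$ contributes only a global phase, so it suffices to implement $e^{is\eta G}$ for $G=J^*G_\lambda J$. We can write $G=\Tr_K[Q(1\otimes\omega)]$. Here $\omega$ is an efficiently generated state on a private register $K$. It contains the label and padding, a random index $l$, $k-1$ copies of $\sigma_\lambda$, work qubits, and any advice of the test. The projection $Q$ inserts $P_j$ as copy $l$, runs the test, checks acceptance, and uncomputes. Thus $e^{i\theta Q}$ is efficient.

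Consider the channel
\[
X\mapsto\Tr_K\big[e^{i\theta Q}(X\otimes\omega)e^{-i\theta Q}\big].
\]
Both this channel and conjugation by $e^{i\theta G}$ equal $X\mapsto X+i\theta[G,X]$, up to $O(\theta^2)$ in diamond norm. Applying the channel $L$ times, with $\theta=s\eta/L$ and a fresh $\omega$ each time, implements $e^{is\eta G}$ with error $O(1/L)$.

We draw $\lambda$ from $L$ equally spaced points. The function $f'/k$ is $O(k)$-Lipschitz, so this changes \eqref{eq:gap} by $O(k/L)$, and it does not affect \eqref{eq:var}. For a suitable polynomial $L$, the total loss in \eqref{eq:win} is at most $\beta^2/(16k)$.

One of the two efficient cheaters therefore wins, for infinitely many $n$, with probability at least $\frac12-3\eps+\beta^2/(16k)$. This exceeds $\frac12+\eps$, contradicting (A2) or (A3).
\end{proof}

\subsection{Proofs of Theorem \ref{thm:weak} and Corollary \ref{cor:equiv}}\label{app:weak}

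\begin{proof}[Proof of Theorem \ref{thm:weak}]
Take $c_1$ rational and $k=\lceil3m\log m/c_1\rceil$. Choose $c$ so small that the hypothesis implies $\eps<1/(256k)$. Lemma \ref{lem:far} gives $\TD(\rho_0,\rho_1)\ge1-e^{-3}>0.9$. Lemma \ref{lem:close}, with $\beta=1/2$, bounds every efficient advantage by $1/2$. Since $1/2<0.9^4$, Fact \ref{fact:polar} gives an EFI pair.

If the bias is negligible, take $k=\lceil nm\log m\rceil$. Lemma \ref{lem:far} gives trace distance at least $1-e^{-c_1n}$, and Lemma \ref{lem:close} applies with $\beta=n^{-a}$ for every $a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are immediate, and (iv)$\Rightarrow$(i) is Theorem \ref{thm:weak}.

The implication (i)$\Rightarrow$(ii) is the standard use of Blum's protocol. Let $\varphi_0,\varphi_1$ be efficient purifications of an EFI pair $\nu_0,\nu_1$. Alice picks a random bit $a$, prepares $\varphi_a$, and sends the part whose state is $\nu_a$. Bob replies with a random bit $b$. Alice sends $a$ and the rest of $\varphi_a$. Bob aborts unless the projection onto $\varphi_a$ succeeds, and the outcome is $a\oplus b$.

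A Bob who biases the outcome predicts $a$ from $\nu_a$, so his gain is negligible. An Alice whose first message has state $\nu$ forces a given outcome with probability at most
\[
\tfrac12\big(F(\nu,\nu_0)^2+F(\nu,\nu_1)^2\big)\le\tfrac12\big(1+F(\nu_0,\nu_1)\big)
\]
\citep{SR}, and $F(\nu_0,\nu_1)$ is negligible.
\end{proof}

\subsection{Proof of Proposition \ref{prop:haag}}\label{app:haag}

\begin{proof}
Fix $j$ and drop it from the notation. Fix $q\ge1$ and give Bob an extra register $\mathbb C^q$. On $\mathcal H\otimes\mathbb C^q$, Alice's algebra is $\mathcal A\otimes1$ and Bob's is $\mathcal B\otimes\mathrm{Mat}_q$.

Call $v=\sum_lX_l\psi\otimes e_l$, with $X_l\in\mathcal E$, an \emph{efficient vector}. It is represented by a sequence $v_n$, and such vectors are dense. For efficient vectors and $P\in\{A,B\}$ put
\[
s_P(v,w)=\lim_{\mathcal U}\tfrac12\big\|v_n|_P-w_n|_P\big\|_1,\qquad
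t(v,w)=\lim_{\mathcal U}\big\|\Tr_Bv_nw_n^*\big\|_1.
\]
These functions are Lipschitz on bounded sets, so they extend continuously to all vectors. Also put
\[
c_P(v,w)=\sup_H\tfrac12\big(\ip v{Hv}-\ip w{Hw}\big),
\]
where $H$ ranges over Hermitian contractions in the algebra of $P$. This function is continuous as well.

\emph{Step 1: $c_P(v,w)\ge s_P(v,w)^4$ for unit vectors.} By continuity, we may assume that $v$ and $w$ are normalizations of efficient vectors whose coefficients have rational real and imaginary parts. A linear combination of block-encoded sequences with such coefficients is a constant multiple of a block-encoded sequence. So $v_n/\|v_n\|$ can be prepared by postselection. The success probability is bounded below on a set in $\mathcal U$, and on that set $n$ attempts give exponentially small error. The same holds for $w_n$. We obtain a uniform generator for the two reduced states on $P$.

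If the inequality fails, choose constants $\alpha,\beta$ with $c_P(v,w)<\beta<\alpha^4$ and $0<\alpha<s_P(v,w)$. The generated pair has trace distance at least $\alpha$ on a set $\mathcal N_0\in\mathcal U$.

Enumerate the uniform efficient tests as $D_1,D_2,\dots$. The $\pm1$-valued output of $D_l$ defines a block-encoded Hermitian contraction on $P$. So $D_l$ has advantage less than $\beta$ on a set $\mathcal N_l\in\mathcal U$. Choose $n_1<n_2<\cdots$ with $n_l\in\mathcal N_0\cap\dots\cap\mathcal N_l$. Fact \ref{fact:polar} gives an EFI pair on $\{n_1,n_2,\dots\}$, contrary to our assumption.

\emph{Step 2: if $v,w$ are unit vectors and $w\perp(\mathcal A\otimes1)v$, then $c_B(v,w)=1$.} For $\gamma\in\{1,i\}$ let $x^\gamma_\pm=(v\pm\gamma w)/\sqrt2$. The unit vectors $x^\gamma_+$ and $x^\gamma_-$ give the same expectation to every element of $\mathcal A\otimes1$. By Step 1, $s_A(x^\gamma_+,x^\gamma_-)=0$.

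In finite dimension, $vw^*$ is a linear combination of the two differences $x^\gamma_+x_+^{\gamma*}-x^\gamma_-x_-^{\gamma*}$, with coefficients $1/2$ and $i/2$. Also, for unit vectors, Uhlmann's theorem gives $\|\Tr_Bvw^*\|_1=F(v|_B,w|_B)\ge1-\TD(v|_B,w|_B)$. Passing to the limit and using continuity,
\[
1-s_B(v,w)\le t(v,w)\le s_A(x^1_+,x^1_-)+s_A(x^i_+,x^i_-)=0.
\]
So $s_B(v,w)=1$, and Step 1 gives $c_B(v,w)=1$.

\emph{Step 3: $N'\subset M$.} Let $T\in N'$, let $v,w$ be as in Step 2, and let $\delta>0$. There is an $E=(1+H)/2$ in Bob's algebra with $0\le E\le1$ and $\ip v{Ev}-\ip w{Ew}\ge1-\delta$. Then $\|(1-E)v\|^2\le\delta$ and $\|Ew\|^2\le\delta$. Since $T\otimes1$ commutes with $E$,
\[
|\ip w{(T\otimes1)v}|\le|\ip{Ew}{(T\otimes1)v}|+|\ip w{(T\otimes1)(1-E)v}|\le2\sqrt\delta\,\|T\|.
\]
Thus $(T\otimes1)v$ is orthogonal to every vector orthogonal to $(\mathcal A\otimes1)v$, so it lies in the closure of that space. As $q$ and $v$ are arbitrary, $T$ lies in the strong closure of $\mathcal A$, which is $M$.
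\end{proof}

\subsection{Proof of Proposition \ref{prop:kitaev}}\label{app:kitaev}

\begin{proof}
For $v\in\mathcal H\otimes\ell^2$ write $\omega_v(X)=\ip v{(X\otimes1)v}$. Identifying $\ell^2\oplus\ell^2$ with $\ell^2$, we have $\omega_{u\oplus v}=\omega_u+\omega_v$. We use three properties of $f^A_j$. The same properties hold for $f^B_j$, with $M_j$ and $N_j$ exchanged.
\begin{enumerate}
\item[(a)] The function $\sqrt{f^A_j}$ is a seminorm bounded by the norm, and $f^A_j\le f^A_{j-1}$.
\item[(b)] We have $f^A_j(u\oplus v)\ge f^A_j(u)+f^A_j(v)$, by taking direct sums of strategies.
\item[(c)] The value $f^A_j(v)$ depends only on the restriction of $\omega_v$ to $N_j$.
\end{enumerate}
To prove (c), suppose that $\omega_u=\omega_v$ on $N_j$. The map $(Z\otimes1)u\mapsto(Z\otimes1)v$, for $Z\in N_j$, extends to a partial isometry $T$ that commutes with $N_j\otimes1$. Since $N_j'=M_j$, we have $T\in M_j\,\bar\otimes\,B(\ell^2)$. Absorbing $T$ into $T_j$ gives $f^A_j(v)\le f^A_j(u)$, and the reverse inequality is symmetric.

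Fix $\delta>0$. We construct positive operators $Y_j\in M_j$ and $Z_j\in N_j$ such that
\begin{equation}\label{eq:dual}
f^B_j(v)\le\omega_v(Y_j)\quad\text{and}\quad f^A_j(v)\le\omega_v(Z_j)\quad\text{for all }v,
\end{equation}
and such that $\ip\psi{Y_jZ_j\psi}$ is nonincreasing in $j$.

\emph{The start.} The initial state of the protocol is a product state, so $\ip\psi{XZ\psi}=\ip\psi{X\psi}\ip\psi{Z\psi}$ for $X\in\mathcal A_0$ and $Z\in\mathcal B_0$. By weak continuity in each variable, this extends to $M_0$ and $N_0$.

Let $Q$ be the projection onto the closure of $M_0\psi$. Then $Q\in M_0'=N_0$, and $QZQ=\ip\psi{Z\psi}Q$ for all $Z\in N_0$. By (a) and (c), $f^A_0(Qv)=p_A^*\|Qv\|^2$, and so
\[
f^A_0(v)\le(1+\delta)p_A^*\|Qv\|^2+(1+1/\delta)\|(1-Q)v\|^2.
\]
We may therefore take $Z_0=(1+\delta)p_A^*Q+(1+1/\delta)(1-Q)$, which satisfies $Z_0\psi=(1+\delta)p_A^*\psi$. Defining $Y_0$ symmetrically, we get
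\[
\ip\psi{Y_0Z_0\psi}=(1+\delta)^2p_A^*p_B^*.
\]

\emph{One message.} Suppose that Alice sends message $j$; the other case is symmetric. Then $M_j\subset M_{j-1}$ and $N_{j-1}\subset N_j$. Take $Z_j=Z_{j-1}$, which satisfies \eqref{eq:dual} by (a).

Every positive normal functional on $M_j$ is the restriction of some $\omega_v$. So for a self-adjoint normal functional $x$ on $M_j$ we can define
\[
\Phi(x)=\inf\big\{\omega_u(Y_{j-1})-f^B_j(v):\ x=(\omega_u-\omega_v)|_{M_j}\big\}.
\]
If $\omega_u=\omega_v$ on $M_j$, then
\[
f^B_j(v)=f^B_j(u)\le f^B_{j-1}(u)\le\omega_u(Y_{j-1}).
\]
Hence $\Phi(0)=0$. By (a) and (b), $\Phi$ is positively homogeneous and subadditive. Combining a representation of $x$ with a fixed representation of $-x$ shows that $\Phi(x)>-\infty$.

The Hahn--Banach theorem gives a real-linear functional $\Lambda\le\Phi$. Taking $u=0$, and then $v=0$, in the definition of $\Phi$ shows that
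\[
0\le f^B_j(v)\le\Lambda(\omega_v|_{M_j})\le\omega_v(Y_{j-1})\quad\text{for all }v.
\]
By the Jordan decomposition, $\Lambda$ is bounded. Since $M_j$ is the dual of its space of normal functionals, $\Lambda$ is evaluation at a self-adjoint $Y_j\in M_j$. This operator satisfies \eqref{eq:dual} and $0\le Y_j\le Y_{j-1}$.

The positive operators $Y_{j-1}-Y_j\in M_{j-1}$ and $Z_{j-1}\in N_{j-1}$ commute, so their product is positive. Thus $\ip\psi{Y_jZ_j\psi}\le\ip\psi{Y_{j-1}Z_{j-1}\psi}$.

\emph{The end.} Taking $T_r=1$ in \eqref{eq:dual} gives $Y_r\ge\Pi^A_0$ and $Z_r\ge\Pi^B_0$. Since $M_r$ and $N_r$ commute, $Y_rZ_r\ge\Pi^A_0Z_r\ge\Pi^A_0\Pi^B_0$. Therefore
\[
(1+\delta)^2p_A^*p_B^*\ge\ip\psi{\Pi^A_0\Pi^B_0\psi}.
\]
Letting $\delta\to0$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:strong}}\label{app:strong}

\begin{proof}
Suppose that infinitely-often EFI pairs do not exist. Propositions \ref{prop:haag} and \ref{prop:kitaev}, together with (B1), give $p_A^*p_B^*\ge p$. It remains to show that $p_A^*\le p_A$ and $p_B^*\le p_B$, since this contradicts $p_Ap_B<p$. We treat Alice; the argument for Bob is the same.

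Fix $\delta>0$ and choose contractions $T_0,\dots,T_r$ that attain $p_A^*$ to within $\delta$. Dilate each to a unitary, using a fresh private qubit. This cannot decrease the winning probability, because the original final vector is the component in which all the new qubits are zero. Absorbing these qubits into $\ell^2$, we may assume that $T_j=e^{iH_j}$, with $H_j$ a bounded self-adjoint element of $M_j\,\bar\otimes\,B(\ell^2)$.

The $*$-algebra $\bigcup_q\mathcal A_j\otimes\mathrm{Mat}_q$ is strongly dense in $M_j\,\bar\otimes\,B(\ell^2)$. By Kaplansky's density theorem, $H_j$ is the strong limit of a bounded net of its self-adjoint elements. On bounded sets, exponentiation and finite products are strongly continuous. At a further cost of $\delta$, we may therefore assume that each $H_j$ lies in $\mathcal A_j\otimes\mathrm{Mat}_q$, for one fixed $q$. We may also assume that its coefficients have rational real and imaginary parts.

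Represent $H_j$ by a sequence of Hermitian operators $H_{j,n}$, symmetrizing if necessary. This sequence is a constant multiple of a block-encoded one, so it is uniformly bounded and its exponential series converges uniformly in $n$. Hence
\[
\lim_{\mathcal U}\big\|\Pi^B_0\,e^{iH_{r,n}}\cdots e^{iH_{0,n}}(\psi_n\otimes e_1)\big\|^2\ge p_A^*-2\delta.
\]

Hamiltonian simulation implements $e^{iH_{j,n}}$ to any fixed accuracy, with a constant number of calls to the block encoding and polynomially many other gates \citep{GSLW}. There are only constantly many $j$. So a uniform polynomial-time Alice makes Bob output $0$ with a probability whose limit along $\mathcal U$ is at least $p_A^*-3\delta$. By (B2), $p_A^*-3\delta\le p_A$, and $\delta$ was arbitrary.

Finally, for a strong coin flip with constant bias $\eps<1/\sqrt2-1/2$, take $p_A=p_B=\frac12+\eps$ and any $p$ strictly between $(\frac12+\eps)^2$ and $\frac12$.
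\end{proof}

\end{document}
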